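\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{ex}[defn]{Example}
\newtheorem{assu}[defn]{Assumption}
\newtheorem{constr}[defn]{Construction}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pf}{\noindent{\sc Proof.~}}
\newcommand{\qed}{\ $\Box$\par\smallskip}

\title{Projective spaces and automorphisms\\
in the moduli stack of surfaces of general type}
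\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Canonical models of surfaces of general type form a Deligne--Mumford stack $\M$. We prove that every morphism $\P^N\to\M$ with $N\ge 11$ is constant: a family of surfaces with rational double points and ample canonical class over $\P^N$ is a product. Nontrivial families exist for $N\le 7$.

We also show that this restriction has no local counterpart. For any action of a finite group $G$ on an affine scheme $Z$ of finite type over $\Qb$, the stack $[Z/G]$ is covered by open substacks of $\M$ which parametrize smooth surfaces. Thus the automorphism group of a surface, its Kuranishi space and the action of the first on the second can be prescribed together.

The first result is proved by studying the periods of the cycles which join two singular points of a fibre, the second by means of abelian covers.
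\end{abstract}

\section{Introduction}

Since Gieseker constructed the moduli space of surfaces of general type \cite{Gi}, much work has gone into finding out how complicated it can be. Fantechi and Pardini \cite{FP} used abelian covers to show that a surface may lie on arbitrarily many components, and that every finite abelian group is the generic automorphism group of a component. Vakil \cite{Va} combined their deformation theory with Mn\"ev's theorem on configurations of lines, and obtained all singularities of finite type over $\Z$, up to smooth factors (``Murphy's law'').

Several related constructions are now available. Rigid surfaces with nonreduced Kuranishi space were found by Bauer and Pignatelli \cite{BP}, and an example with ample canonical class by B\"ohning, von Bothmer and Pignatelli \cite{BBP}. Lubotzky and Stover \cite{LS} realized every finite group as the automorphism group of a ball quotient surface, and Bragg and Lieblich \cite{BL} proved a Murphy's law for residual gerbes. One is led to ask whether the moduli stack $\M$ of canonical models is subject to any restriction at all. We show that the answer is yes globally, and no locally.

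Families of {\em smooth} minimal surfaces of general type over $\P^1$ are isotrivial, by a theorem of Migliorini \cite{Mi}. This was extended to higher dimension in \cite{Ko}, \cite{VZ} and to equisingular families in \cite{Pk}. Such results do not hold for $\M$: as soon as nodes may appear there are Lefschetz pencils, and large linear systems give families over $\P^7$. Our main theorem \ref{mainthm} says that there is nevertheless an absolute bound: {\em every family of surfaces with rational double points and ample canonical class over $\P^N$, $N\ge 11$, is trivial}. No assumption is made on the invariants of the fibres, on the singularities of the general fibre or on the total space.

The proof follows the singular points of the fibres. If they vary, they degenerate further and further, like the ramification points of a cover of $\P^N$ in the theorem of Gaffney and Lazarsfeld \cite{GL}, and must do so within the series $A_m$ and $D_m$. When two such points are close, the period of a cycle joining them is a section of $K_{X/\P^N}^{-1}$ which vanishes where they collide. We show that the cohomology class of this section is incompatible with Deligne's form of the Fulton--Hansen theorem. Hence these points do not collide, and a maximum principle then prevents them from degenerating.

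Our second result, theorem \ref{local}, is that {\em every quotient $[Z/G]$ of an affine scheme of finite type over $\Qb$ by a finite group is, Zariski locally, an open substack of $\M$}. There is no smooth factor, the action need not be faithful, and the surfaces are smooth. This determines the possible local structures of $\M$, and in particular the possible generic automorphism groups of the components through a point, the subject of \cite{FP}. As in \cite{Va} and \cite{BBP}, we encode equations by incidences of curves and take an abelian cover branched on these curves. The new points are that our curves live on a scheme fibred over $[Z/G]$, that they are in general position although they have no moduli of their own, and that a free quotient of order three removes the Galois group from the automorphisms.

Section 2 contains the notation and two preliminary lemmas. Periods are discussed in section 3, and the main theorem is proved in section 4. In section 5 we prove theorem \ref{local}, using a configuration of curves whose construction is postponed to section 7; these two sections do not depend on sections 3 and 4. Section 6 collects the consequences for moduli.

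\section{Notation and conventions}

We work over $\C$. A {\em canonical surface} is a projective surface with at most rational double points and ample canonical class. Families are flat and projective. We denote by $\M$ the stack of canonical surfaces and by $\M^{\rm sm}$ the open substack of smooth ones. Cohomology has rational coefficients unless others are indicated. The two pullbacks of a class $c$ on $V$ to $V\times V$ are written $c_1$, $c_2$.

\smallskip\noindent{\em Abelian covers.} Let $p$ be a prime, $A=(\Z/p)^2$, and let $\rho:X\to Y$ be an $A$-cover of smooth surfaces, branched on a simple normal crossing divisor $D$. The {\em label} of a component $C$ of $D$ is the generator $g_C$ of its inertia group which acts by $e^{2\pi i/p}$ in the normal direction. For a character $\chi:A\to\Z/p$, let $a_C\in\{0,\dots,p-1\}$ represent $\chi(g_C)$, and let $D_\chi$ be the sum of the components with $a_C\ne p-1$. By \cite[theorem 2.1, proposition 4.1]{Pa}, $\rho_*\O_X=\bigoplus L_\chi^{-1}$ and
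\begin{equation}\label{pardini}
pL_\chi\equiv\sum a_CC,\qquad (\rho_*T_X)^\chi=T_Y(-\log D_\chi)\otimes L_\chi^{-1}.
\end{equation}

The next lemma is an application of Viehweg's fibre product argument.

\begin{lem}\label{ample}
If a family $f:X\to\P^N$ of canonical surfaces has two nonisomorphic fibres, then $K=K_{X/\P^N}$ is ample on $X$.
\end{lem}
\Pf We use two facts on families of stable pairs over a normal projective base, both recalled in \cite[\S2.5]{PX}. The relative log canonical divisor is nef \cite{Fu}. If the fibres are klt and the variation is maximal, the direct images of its sufficiently divisible multiples are big \cite{KP}.

A nonconstant morphism from $\P^N$ is finite. Hence for suitable $\nu$ the vector bundle $E=f_*\O(\nu K)$, of rank $r$ say, has ample determinant. The inclusion $\det E\subset E^{\otimes r}$ defines a divisor $\Gamma$ on the $r$-fold fibre product $X^{(r)}$ which contains no fibre and is linearly equivalent to $\nu K_{X^{(r)}/\P^N}-\det E$. For small rational $\eps>0$, all fibres of $(X^{(r)},\eps\Gamma)$ are stable klt pairs. Restricting $K_{X^{(r)}/\P^N}+\eps\Gamma$ to the diagonal, we see that $r(1+\eps\nu)K-\eps f^*\det E$ is nef. Since $K$ is $f$-ample, it is ample.
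\qed

The following Barth--Lefschetz statement is obtained from Deligne's join construction (compare \cite{FL}).

\begin{lem}\label{join}
Let $N\ge 11$ and let $V\to\P^N$ be a finite morphism, with $V$ connected. Assume that $V$ has locally a holomorphic homeomorphism onto the zero set of five holomorphic functions on a manifold of dimension $N+1$. Let $\eta$ be the hyperplane class on $V$, and $F=V\times_{\P^N}V$. Then the map $H^i(V\times V)\to H^i(F)$ is onto for $i=2$, and has kernel $(\eta_1-\eta_2)H^{i-2}(V\times V)$ for $i=2,3$.
\end{lem}
\Pf Let $V^*$ be the pullback to $V$ of $\C^{N+1}\setminus 0$, and $J=(V^*\times V^*)/\C^*$. This is a $\C^*$-bundle over $V\times V$ with class $\eta_1-\eta_2$. The natural map $\nu:J\to\P^{2N+1}$ is quasi-finite. It is finite over a neighbourhood of the linear space $\Pi=\{(v:v)\}$, and $\nu^{-1}(\Pi)=F$.

We use perverse sheaves \cite[\S4.1]{BBD}. The local assumption gives $\Q_V[N-4]\in{}^pD^{\ge0}$, and likewise $\Q_J[2N-7]\in{}^pD^{\ge0}$. Hence $R\nu_*\Q_J[2N-7]\in{}^pD^{\ge0}$. As $\P^{2N+1}\setminus\Pi$ is a union of $N+1$ affine open sets, Artin's vanishing theorem gives $H^i_c(\P^{2N+1}\setminus\Pi,R\nu_*\Q)=0$ for $i<N-7$. So $H^i(J)\to H^i(F)$ is bijective for $i\le2$ and injective for $i=3$. We conclude by the Gysin sequence of $J$, since multiplication by $\eta_1-\eta_2$ is injective on $H^1(V\times V)$ by the K\"unneth formula.
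\qed

\section{Periods of rational double points}

\begin{assu}\label{assu}
In this section and the next, $f:X\to\P^N$ is a family of canonical surfaces, $N\ge 11$, and $K=K_{X/\P^N}$ is ample on $X$.
\end{assu}

By a singular point we always mean a singular point of a fibre. We recall the local theory from \cite{Sl}, \cite{Lo}, \cite{KM}. Let $x$ be a singular point and $b=f(x)$; let $R_x$, $\h$ and $W$ be the root system, Cartan algebra and Weyl group of $x$. The semiuniversal deformation of the singularity has base $\h/W$, and has a simultaneous resolution over $\h$. A {\em presentation} at $x$ is a germ $(\P^N,b)\to(\h/W,0)$, together with an identification of $(X,x)$ with the pullback of this deformation.

Let $b'$ be near $b$ and let $h\in\h$ lie over its image. Then $R_x$ is identified with the set of classes of square $-2$ in the integral homology of the minimal resolution of the local fibre over $b'$. The singular points $x'$ of this local fibre correspond to the irreducible components $R_{x'}$ of $\{\alpha\in R_x\mid\alpha(h)=0\}$, and these roots are combinations of exceptional curves. The semiuniversal family is quasi-homogeneous, and its residue form $\omega_0$, suitably normalized, has periods $\int_\alpha\omega_0=\alpha(h)$.

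We need the equations for the types $A_{m-1}$ and $D_m$. Put $e=1$ in the first case and $e=2$ in the second. Let $a_1,\dots,a_m$ be the usual linear forms on $\h$, so that the roots are $a_i-a_j$, resp.\ $\pm a_i\pm a_j$. With $P(z)=\prod(z-a_i^e)$, the families are
\begin{equation}\label{models}
uv=P(z),\qquad\hbox{resp.}\qquad u^2+v^2z+2tv+\frac{P(z)+t^2}{z}=0,\quad t^2=-P(0).
\end{equation}

\begin{lem}\label{period}
Let $\omega=g\omega_0$ be a generator of $K$ at $x$, and $\alpha\in R_x$. Then $\int_\alpha\omega=\alpha(h)u_\alpha(h,b')$, where $u_\alpha$ is holomorphic and $u_\alpha(0,b)=g(x)$.
\end{lem}
\Pf Write $g$ as a holomorphic function of three ambient coordinates and of $b'$. Then $\int_\alpha g\omega_0$ is defined and holomorphic on the germ of $\h\times\P^N$ at $(0,b)$. It vanishes when $\alpha(h)=0$, since $\alpha$ is then a combination of compact curves, so it is divisible by $\alpha(h)$. Replace $h$ by $\lambda h$ and let $\lambda\to0$. By quasi-homogeneity the cycle shrinks to $x$ and $\omega_0$ is multiplied by $\lambda$, so the quotient tends to $g(x)$.
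\qed

Let $\Sigma_\tau\subset X$ be the locally closed set of singular points of type $\tau$. Near one of its points, it maps isomorphically to the inverse image of $0\in\h/W$. So its components have dimension at least $N-\hbox{rank}\,\tau$. We call a singular point {\em stationary} if the germ $(\P^N,b)\to\h/W$ is constant, that is, if $\Sigma_\tau$ has dimension $N$ there.

\begin{prop}\label{deepest}
{\rm (i)} A compact irreducible component of $\Sigma_\tau$ has dimension $0$ or $N$.

{\rm (ii)} If there is a nonstationary point whose root system $R$ has rank less than $N$, then there is one whose root system properly contains $R$.

{\rm (iii)} All points of type $E_6$, $E_7$, $E_8$ are stationary.
\end{prop}
\Pf (i) Otherwise there is a nonconstant map $\gamma:\Gamma\to\Sigma_\tau$ from a smooth complete curve, whose image contains a nonstationary point $x$. Choose a vector field $\xi$ on $\P^N$ such that the presentation at $x$ is not constant on the integral curve through $f(x)$. Pull the family back by $(s,t)\mapsto\exp(t\xi)f\gamma(s)$, for $s\in\Gamma$ and small $t$.

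Given a local generator $\omega$ of $K$ at a point of $\gamma(\Gamma)$, let $p_j(\omega)$ be the $j$-th elementary symmetric function of the periods $\int_\alpha\omega$ over all roots. It is a holomorphic function of $(s,t)$. Set $r=\min_j\ord_t(p_j)/j$. For general $s$ the largest period has the order of $|t|^r$. By lemma \ref{period} and the connectedness of $\Gamma$, the number $r$ is independent of all choices, and it is finite by the choice of $\xi$. Take $j$ attaining the minimum, and let $c(\omega)$ be the coefficient of $t^{rj}$ in $p_j(\omega)$. The same lemma gives $c(g\omega)=(g\circ\gamma)^jc(\omega)$. So $c(\omega)\omega^{-j}$ is a nonzero holomorphic section of $\gamma^*K^{-j}$, which is impossible.

(ii) A component of $\Sigma_\tau$ through the given point has dimension strictly between $0$ and $N$, so it is not compact. A point of its boundary has the required properties.

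(iii) This follows from (ii), as an irreducible simply laced root system containing $E_6$ is of type $E$.
\qed

\section{Main theorem}

By proposition \ref{deepest}(iii), the set $\Sigma$ of points of type $A_m$, $m\ge4$, or $D_m$, $m\ge5$, is closed in $X$. In the equations (\ref{models}) its points correspond to the roots of $P$ of multiplicity at least five. We want to show that they are all stationary. To give a sign to the cycle joining two of them, we pass to a double cover.

\begin{constr}\label{oriented}{\rm
An {\em orientation} at $x\in\Sigma$ is, in type $A$, one of the two $W$-orbits $\{a_i\}$, $\{-a_i\}$; in type $D$ it is the orbit $\{\pm a_i\}$. This notion depends only on $R_x$. Let $\tilde\Sigma$ be the set of oriented points $(x,O)$. In type $A$ we choose the presentation so that $O=\{a_i\}$. Consider the germ
\begin{equation}\label{chart}
\{(a,b')\in\C\times\P^N\mid a^e\hbox{ is a root of $P(\,\cdot\,,b')$ of multiplicity}\ge5\}.
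\end{equation}
A point $(a,b')$ of it determines a point $x'\in\Sigma$ over $b'$, and the forms $w\in O$ with $w(h)=a$ restrict to an orientation at $x'$.

We take the sets (\ref{chart}) as charts of $\tilde\Sigma$. They make $\tilde\Sigma\to\Sigma$ a double cover, unramified over the points of type $A$, and given by the quotient by $a\mapsto-a$ near those of type $D$. The changes of chart are homeomorphisms commuting with finite maps to $\P^N$, so they are holomorphic for the weakly normal structures. Thus $\tilde\Sigma$ is a compact complex space, finite over $\P^N$, and lemma \ref{join} applies to its connected components.}
\end{constr}

\begin{prop}\label{inject}
Every connected component $V$ of $\tilde\Sigma$ maps injectively to $\P^N$, and $H^2(V)=\Q\eta$.
\end{prop}
\Pf Let $F=V\times_{\P^N}V$, and let $\Delta\subset F$ be the diagonal.

\smallskip\noindent{\sc First step:} {\em a class supported on $\Delta$.} Given two points $(a,b')$, $(a',b')$ of a chart, choose $w,w'\in O$ with $w(h)=a$, $w'(h)=a'$ and $w\ne\pm w'$. Then $\alpha=w-w'$ is a root, well defined modulo exceptional curves. If both points are close to an oriented point $x'$, then $\alpha\in R_{x'}$, and the chart at $x'$ gives the same root.

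For a local generator $\omega$ of $K$, consider the continuous section $(\int_\alpha\omega)\,\omega^{-1}$ of the pullback of $K^{-1}$ to $F$ by the first projection. Lemma \ref{period}, applied at the points of $\Delta$, shows that two such sections differ by a continuous factor equal to $1$ on $\Delta$. A partition of unity therefore gives a section on a neighbourhood of $\Delta$ which in each chart is $a-a'$ times a continuous generator. The pullback of the Thom class by this section is a class $\delta\in H^2(F,F\setminus\Delta)$; we use the same letter for its image in $H^2(F)$. It has the following properties:
\begin{enumerate}
\item $\delta|_\Delta=-K$, and $\delta$ is invariant under the exchange of the factors;
\item $\delta c=0$ for every $c\in H^*(F)$ with $c|_\Delta=0$;
\item on an irreducible subvariety of $F$ not contained in $\Delta$, $\delta$ is represented by an effective divisor, locally that of $a-a'$.
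\end{enumerate}

\noindent{\sc Second step:} {\em the K\"unneth components of $\delta$.} By lemma \ref{join}, $\delta$ is the restriction of a symmetric class $u_1+u_2+\theta$, with $u\in H^2(V)$ and $\theta\in H^1(V)\otimes H^1(V)$. For a linear form $\lambda$ on $H^1(V)$ let $\gamma_\lambda=(1\otimes\lambda)\theta$, and let $U$ be the span of the $\gamma_\lambda$. By symmetry $\theta\in U\otimes U$. We claim that any product of three elements of $U$ is zero.

Let $\beta\in H^1(V)$. Then $\delta(\beta_1-\beta_2)=0$ on $F$, so $(u_1+u_2+\theta)(\beta_1-\beta_2)$ is a multiple of $\eta_1-\eta_2$. The component in $H^2\otimes H^1$ gives
$$\theta\beta_1=u\otimes\beta+\eta\otimes\beta'$$
for some $\beta'\in H^1(V)$. Hence $\gamma_\lambda\beta\in\Q\eta$ whenever $\lambda(\beta)=0$. As $(\gamma_\lambda\beta)^2=0$ and $\eta^2\ne0$, we get $\gamma_\lambda\beta=0$. So $\gamma_\lambda$ annihilates a subspace of codimension at most one of $H^1(V)$, and therefore annihilates all products of two classes of degree one. This proves the claim.

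\smallskip\noindent{\sc Final step.} Put $\kappa=(K_1+K_2)/2$, an ample class on $F$, and $q=\delta+\kappa$. If $v=\theta|_\Delta$, then $2u+v=-K$, so $q$ is the restriction of $\theta-(v_1+v_2)/2$. Each term of $q^3$ has at least three factors from $U$ on the same side, hence $q^3=0$. On the other hand $q|_\Delta=0$, so $q\delta=0$ and $q^2=q\kappa$. Thus
$$0=q^3=q\kappa^2=\delta\kappa^2+\kappa^3.$$
The right hand side is positive on every irreducible threefold in $F$ not contained in $\Delta$. But $F$ is locally given by ten equations in a manifold of dimension $N+2$, so all its components have dimension at least $N-8\ge3$. Hence $F=\Delta$.

Finally, for $c\in H^2(V)$ the class $c_1-c_2$ vanishes on $F$. By lemma \ref{join} it is a multiple of $\eta_1-\eta_2$, so $c\in\Q\eta$.
\qed

\begin{prop}\label{constant}
The type of the singularity is constant on every connected component $V$ of $\tilde\Sigma$.
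\end{prop}
\Pf A chart of type $D$ is invariant under $a\mapsto-a$, so $a=0$ on it by proposition \ref{inject}. Hence the points of $V$ are all of type $A$ or all of type $D$. Let $S$ be the normalization of an irreducible component of $V$, so that $\dim S\ge N-4$, and let $\sigma:S\to\Sigma$ be the natural map. Let $A_{\mu-1}$ or $D_\mu$ be the generic type on $S$. Locally on $S$, after a translation of $z$ in type $A$, we have
$$P(z,s)=z^\mu Q(z,s),\qquad Q(0,s)\not\equiv0,$$
where $\sigma(s)$ is the point with $z=0$. The type jumps exactly where $Q(0,s)=0$.

The roots $z_j$ of $Q$, and their differences, are periods of $\omega_0$ in type $A$ and products of two periods in type $D$. Lemma \ref{period} thus gives the following rule.

\smallskip
$(*)$ {\em For two presentations defined near $\sigma(s_0)$, the roots $z_j$ which tend to $0$ at $s_0$ correspond to each other. These roots and their differences change by factors which tend, at $s_0$, to the $e$-th power of the ratio of the two forms $\omega_0$.}

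\smallskip\noindent
In particular the functions $Q(0,s)$ define an effective Cartier divisor $D$ on $S$. Suppose that $D\ne0$.

\smallskip\noindent{\sc First step:} {\em $D$ is ample.} Let $\mathcal T$ be the rank three bundle on $V$ of Zariski tangent spaces to the fibres. Let $\mathcal N^{-1}\subset{\rm Sym}^2\mathcal T^*$ be the line bundle spanned by the quadratic part of a local equation. Let $\ell\subset\mathcal T$ be the kernel of this quadratic form in type $A$, and in type $D$ the double root of the cubic part on the kernel. In (\ref{models}), $\ell$ is the $z$-axis.

At a point of the generic type the socle of the Tjurina algebra is spanned by $z^{\mu-2}$, and is canonically $\ell^{2-\mu}$. The Hessian determinant of the equation generates the socle, so it gives a canonical element of $\ell^{2-\mu}\otimes(\det\mathcal T)^{-2}\otimes\mathcal N^3$. In the coordinates (\ref{models}) it is a nonzero constant times $Q(0,s)z^{\mu-2}$. Hence $\O_S(D)$ is the pullback of a line bundle on $V$. By proposition \ref{inject} its class is a multiple of $\eta$, and the multiple is positive since $D$ is effective and nonzero.

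\smallskip\noindent{\sc Second step:} {\em a function on $S$.} Let $k\ge1$ be the largest integer such that nonzero roots of $Q$ of multiplicity $k$ accumulate at $z=0$ over some point of $S$. A nonzero root of multiplicity at least five would give a second point of $V$ over the same point of $\P^N$, so $k\le4$.

In each chart let $\Lambda^\circ$ be the set of pairs $(z,s)$, with $z$ a nonzero root of multiplicity $k$, and let $\Lambda$ be the normalization of its closure. The components of $\Lambda$ have dimension at least $\dim S+1-k\ge2$. Near the divisor $E=\{z=0\}$ of $\Lambda$, the holomorphic function $\rho=z^k\,\partial^kQ/\partial z^k$ vanishes exactly on $E$, by the choice of $k$. Note that $E\to S$ has finite fibres.

Give $K$ and $\O_S(D)$ Fubini--Study metrics, and let $1_D$ be the canonical section of $\O_S(D)$. On $\Lambda^\circ$ set
$$n=\frac{|z|^{1/e}}{\|\omega_0(\sigma(s))\|},\qquad r=|\rho|\,\left\|\frac{1_D}{Q(0,s)}\right\|.$$
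We have $\rho=k!\,z^k\prod_{z_j\ne z}(z-z_j)$ and $Q(0,s)=\prod(-z_j)$. Hence, by $(*)$, a change of presentation multiplies $n$ and $r$ by factors which tend to $1$ as $(z,s)\to(0,s_0)$.

Cover $S$ by finitely many relatively compact open subsets of charts. Let $\lambda>0$ be the minimum of $\ord(z)/(e\ord(\rho))$ over the finitely many components of the divisors $E$ which meet the inverse images of their closures. Over these sets a power of $z^{1/e}/\rho^\lambda$ is holomorphic near $E$, because $\Lambda$ is normal. It is not identically zero on a component attaining the minimum. So
$$\Phi(s_0)=\limsup_{\Lambda^\circ\ni(z,s)\to(0,s_0)}\frac{n}{r^\lambda}$$
(taken to be $0$ if there is no such sequence) is a well defined, finite, upper semicontinuous function on $S$, and it is not identically zero.

\smallskip\noindent{\sc Final step.} Let $s_0$ be a maximum point of $\Phi$. The function $n/r^\lambda$ extends continuously across $E$. Its restriction to $E$ is bounded by $\Phi$, and equals $\Phi(s_0)$ at some point over $s_0$. Near that point its logarithm is a pluriharmonic function plus
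$$-\log\|\omega_0\|-\lambda\log\|1_D/Q(0,s)\|.$$
On a nonconstant disc in $E$ through the point, it is therefore subharmonic and not harmonic. It cannot have a local maximum. This contradiction shows that $D=0$.
\qed

\begin{thm}\label{mainthm}
For $N\ge11$, every family of canonical surfaces over $\P^N$ is a product.
\end{thm}
\Pf Suppose that two fibres are not isomorphic. Then assumption \ref{assu} holds, by lemma \ref{ample}. By proposition \ref{constant}, each irreducible component of $\Sigma$ is a compact component of some $\Sigma_\tau$. Its dimension is at least $N-4$, hence is $N$ by proposition \ref{deepest}(i). So all singular points of rank at least five are stationary, and by proposition \ref{deepest}(ii) so are all the others.

The family is thus locally trivial along its singular locus. Successive blowups of this locus give a smooth projective family of minimal surfaces of general type. By Migliorini's theorem \cite{Mi} (see also \cite{VZ}) it is isotrivial on every line, a contradiction.

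So all fibres are isomorphic to one surface $X_0$. The scheme of isomorphisms from $X_0\times\P^N$ to $X$ is finite, unramified and surjective over $\P^N$. A dominant component of it is an \'etale cover of $\P^N$, hence a section.
\qed

\section{Covers with prescribed deformations and automorphisms}

Let $Z$ be an affine scheme of finite type over $\Qb$ with an action of a finite group $G$, and fix $z\in Z(\Qb)$. Let $H=\langle h\rangle$ be a group of order three. By the Godeaux--Serre construction \cite{Se}, there is a smooth complete intersection surface $Y$ over $\Qb$, with ample canonical class, on which $G\times H$ acts freely. It is simply connected.

The quotient $T=(Y\times Z)/G$ is a quasiprojective scheme on which $H$ acts freely. Each $z'\in Z$ gives an unramified morphism $\phi_{z'}:Y\to T$, and we write $\phi=\phi_z$. Given a finite set $\mathcal C$ of divisors on $T$, we call their pullbacks by $\phi$ the {\em members}. A {\em multiple point} is a point of $Y$ lying on at least three of the members and their $H$-translates.

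\begin{prop}\label{config}
There are an $H$-linearized ample line bundle $L$ on $T$ and an integer $r$ with the following property. For every $n\ge7$ there is a finite set $\mathcal C$ of zero divisors of sections of $L$ or $L^2$, defined over $\Qb$ and containing $n$ disjoint subsets called blocks, such that:
\begin{enumerate}
\item[\rm(a)] The members and their translates are smooth and pairwise transversal. Three of them with a common point are translates of members by the same element of $H$, and locally on $T$ the equation of each lies in the ideal of the other two.
\item[\rm(b)] The members through a multiple point involve at most two blocks. For every member there is another one with which it shares no multiple point.
\item[\rm(c)] Every block contains $r$ members in $|\phi^*L^2|$ whose sum has normal crossings and whose equations define an unramified morphism $Y\to\P^{r-1}$.
\item[\rm(d)] Let $Y_R$ be a deformation of $Y$, together with all the members, over a local Artinian $\C$-algebra $R$. Assume that each multiple point extends to a section lying on all the members through it. Then the deformed members are the pullbacks of $\mathcal C$ by a unique extension $Y_R\to T$ of $\phi$.
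\item[\rm(e)] A morphism $Y\to T$ under which the divisors of $\mathcal C$ pull back to distinct curves is determined by these curves, indexed by $\mathcal C$.
\end{enumerate}
\end{prop}

This is proved in section 7. Put $\Theta=\phi^*L$, and fix $\mathcal C$ with $n\ge 7$ and $n>(K_Y+2r\Theta)\Theta$. Let $\pi:\tilde Y\to Y$ be the blowup of the multiple points $P$, with exceptional curves $E_P$. Let $D$ be the sum of the $E_P$ and of the strict transforms of the members and their translates. It has simple normal crossings. The divisor $K_{\tilde Y}+D$ is $\pi^*K_Y$ plus an effective divisor supported on $D$, and it has positive degree on each component of $D$ by adjunction. Hence it is ample.

\begin{constr}\label{cover}{\rm
Let $\zeta=e^{2\pi i/3}$, and let $h$ act on $\Z[\zeta]$ as multiplication by $\zeta$. Choose $g_C\in\Z[\zeta]$ for each member $C$. Give $h^aC$ the label $\zeta^ag_C$, and give $E_P$ the sum of the labels of the curves through $P$. By (a), every label has the form $\zeta^a\sum_{C\in I}g_C$ for a nonempty set $I$ of members. Two distinct linear forms of this kind have no constant real ratio, and none is a convex combination of two others. So for a general choice of the $g_C$:
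\begin{enumerate}
\item distinct forms give labels which are independent over $\mathbf R$;
\item no three distinct labels lie on an affine line;
\item labels with the same absolute value lie in the same $H$-orbit.
\end{enumerate}
The real linear maps permuting the labels form a finite group containing $H$, so they are isometries and preserve each $H$-orbit. A reflection would fix a label in every orbit, against the first condition. So this group is $H$.

Let $p$ be a large prime and $A=\Z[\zeta]/p$. The first two conditions then hold in $A$. Also, an automorphism of $A$ permuting the labels lies in $H$, because finitely many integral determinants decide whether a permutation of the labels is linear.

By (a) there is an invariant open neighbourhood $Z^\circ$ of $z$ over which the configuration on $Y\times Z$ is equisingular; we assume that all its connected components meet $Gz$. Blowing up the locus of multiple points gives a family of pairs $(\tilde Y_{z'},D_{z'})$ over $Z^\circ$. If $s_C$ is an equation on $T$ of the member $C$, then
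$$\tau=\sum_{C,a}\zeta^ag_C\otimes h^as_C$$
is a morphism from the complement of the configuration to the torus $\Z[\zeta]\otimes\C^*$; it is well defined since $1+\zeta+\zeta^2=0$. It is $G$-invariant and $H$-equivariant. Pull back by $\tau$ the $p$-th power map of the torus. This cover extends over the boundary by means of the algebra
$$\bigoplus_\chi\O(\lfloor{\rm div}(\tau^\chi)/p\rfloor)\,\tau^{\chi/p},$$
where $\chi$ runs over the characters of the torus modulo $p$.

We obtain a family of connected $A$-covers $\tilde X_{z'}\to\tilde Y_{z'}$ with the given labels, on which $(A\rtimes H)\times G$ acts. It is smooth, because intersecting components have independent labels. For large $p$ the divisor $K_{\tilde Y}+(1-1/p)D$ is ample, so the fibres have ample canonical class. Since $H$ acts freely, the surfaces $X_{z'}=\tilde X_{z'}/H$ define a morphism
$$\Psi:[Z^\circ/G]\longrightarrow\M^{\rm sm}.$$
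We write $\tilde X$ and $X$ for the fibres over $z$.}
\end{constr}

\begin{lem}\label{vanish}
The group $A$ acts trivially on $H^1(\tilde X,T_{\tilde X})$, and $H^1(\tilde X,\F_3)=0$.
\end{lem}
\Pf Fix a character $\chi\ne0$. It takes the value $0$ on at most one label, and the value $p-1$ on at most two. By (b) these labels involve at most six blocks. Let $D'\subset Y$ be the divisor given by (c) in another block. Then $0<a_C<p-1$ for every component $C$ of $\pi^*D'$.

\smallskip\noindent{\sc First step:} $H^1(\pi^*T_Y(-\log D')\otimes L_\chi^{-1})=0$. For small $\eps>0$, $L_\chi-\eps\pi^*D'$ is numerically equivalent to a divisor supported on $D$ with coefficients in $[0,1)$. So $H^1(L_\chi^{-1})=0$ by the Kawamata--Viehweg theorem. By (c), logarithmic differentials give an exact sequence of vector bundles
$$0\to T_Y(-\log D')\to\O_Y^{r-1}\to\mathcal E\to0,$$
and it is enough to show that there is no nonzero map $L_\chi\to\pi^*\mathcal E$. As $\mathcal E$ is globally generated, such a map would give $L_\chi\cdot\pi^*\Theta\le c_1(\mathcal E)\Theta=(K_Y+2r\Theta)\Theta<n$. But for each member $C$ the integer $a_C+a_{hC}+a_{h^2C}$ is a nonzero multiple of $p$, so $L_\chi\cdot\pi^*\Theta\ge n$ by (\ref{pardini}).

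\smallskip\noindent{\sc Second step:} {\em if $C$ is a member or a translate, with strict transform $\tilde C$, then $L_\chi\tilde C>C^2$.} We have
$$L_\chi\equiv\pi^*\sum_{C'}\frac{a_{C'}}{p}C'-\sum_P\eps_PE_P,\qquad\eps_P=\Big\lfloor\sum_{C'\ni P}\frac{a_{C'}}{p}\Big\rfloor.$$
We may assume that $C$ is a member. The first term contributes at least the sum of the $C'C$ over all members $C'$, including $C$. Since $\eps_P$ is less than the number of curves through $P$, the sum of the $\eps_P$ for $P\in C$ is at most the sum of the $C'C$ over the members $C'\ne C$ which share a multiple point with $C$. The inequality follows from (b).

\smallskip\noindent{\sc Third step:} {\em the sheaf $\mathcal Q=\pi^*T_Y/T_{\tilde Y}(-\log D_\chi)$ satisfies $H^0(\mathcal Q\otimes L_\chi^{-1})=0$.} There is an exact sequence
$$0\to\bigoplus_{B\subset D_\chi}\O_B(B)\to\mathcal Q\to\bigoplus_P\O_{E_P}(1)\to0.$$
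For each strict transform $\tilde C\subset D_\chi$ there is also a map $\mathcal Q\to\O_{\tilde C}(\pi^*C)$. It is injective on $\O_{\tilde C}(\tilde C)$, and at the point $\tilde C\cap E_P$ it agrees with the map to the fibre $T_PY/T_PC$ of $\O_{E_P}(1)$.

Let $s$ be a section of $\mathcal Q\otimes L_\chi^{-1}$. By the second step it is killed by all these maps. So its image in $\O_{E_P}(1-\eps_P)$ vanishes where $E_P$ meets the strict transforms in $D_\chi$. There is at least one such point, and there are at least two if $\eps_P=0$, because $2(p-1)\ge p$. Hence the image is zero, and $s$ is a section of the first term of the sequence. Its components on the $\tilde C$ vanish, and so do those on the $E_P$, where the degree is $-1-\eps_P$.

\smallskip
Now $T_{\tilde Y}(-\log D_\chi)$ is a subsheaf of $\pi^*T_Y(-\log D')$, and the quotient is contained in $\mathcal Q$. The first and third steps and (\ref{pardini}) give $H^1(T_{\tilde X})^\chi=0$.

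For the second assertion, decompose $H^1(\tilde X,\overline\F_3)$ according to the characters of $A$. The invariant part is $H^1(\tilde Y,\overline\F_3)=0$. For $\chi\ne0$ the $\chi$-part of the direct image of $\overline\F_3$ vanishes on $\pi^{-1}(D')$. So its $H^1$ is a summand of $H^1_c(U,\overline\F_3)=H_3(U,\overline\F_3)$, where $U\subset\tilde X$ is the inverse image of $Y\setminus D'$. This group is zero, since $U$ is a resolution of a normal affine surface.
\qed

\begin{lem}\label{etale}
The morphism $\Psi$ is \'etale at $z$.
\end{lem}
\Pf We construct the inverse of the natural map from $R$-points of $(Z,z)$ to deformations of $X$ over a local Artinian algebra $R$. A deformation $X_R$ lifts to an $H$-equivariant deformation $\tilde X_R$. The deformation functor of $\tilde X$ is prorepresentable, and $A$ acts trivially on its tangent space, hence on the functor. So the action of $A$ extends to $\tilde X_R$ (compare \cite[\S3]{FP}). The quotient is a deformation of $\tilde Y$ and of all the components of $D$. Contracting the exceptional curves we get a deformation $Y_R$ as in (d), with an action of $H$.

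The morphism $Y_R\to T$ given by (d) lifts uniquely to a morphism $Y_R\to Y\times Z$ extending $y\mapsto(y,z)$, since $Y\times Z\to T$ is \'etale. Its first component trivializes $Y_R$. Its second component is an $R$-point of $Z$, because $Z$ is affine and $H^0(\O_{Y_R})=R$. The action of $H$ on $Y_R$ is the constant one, as $H^0(T_Y)=0$. So the whole deformed configuration is the fibre over this $R$-point. A deformation of $(\tilde Y,D)$ carries a unique deformation of the cover, and automorphisms of $\tilde X$ extend in at most one way. Hence $X_R$ is the fibre over the same point, and the point is unique by (d).
\qed

\begin{lem}\label{isom}
For $p$ large and $z_1,z_2\in Z^\circ$, the isomorphisms $X_{z_1}\to X_{z_2}$ correspond bijectively to the elements $g\in G$ with $gz_1=z_2$.
\end{lem}
\Pf By lemma \ref{vanish} and the topological local triviality of the family, $\tilde X_{z_i}$ is the only connected cyclic \'etale triple cover of $X_{z_i}$. So an isomorphism lifts to $\psi:\tilde X_{z_1}\to\tilde X_{z_2}$, normalizing $H$.

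By Xiao's theorem \cite{Xi}, a minimal surface of general type has at most $42^2K^2$ automorphisms. The number $K^2_{\tilde X}/p^2$ is bounded independently of $p$. So for large $p$ the index of $A$ in $Aut(\tilde X_{z_i})$ is less than $p$, and $A$ is the only Sylow $p$-subgroup. Hence $\psi$ normalizes $A$, and induces an automorphism of $A$ which permutes the labels. After composing $\psi$ with an element of $H$, we may assume that this automorphism is the identity.

Then $\psi$ descends to an automorphism $\sigma$ of $Y$ such that $\phi_{z_1}$ and $\phi_{z_2}\sigma$ pull back each divisor of $\mathcal C$ to the same curve. By (e) these two morphisms coincide, which means that $\sigma$ is an element $g\in G$ with $gz_1=z_2$. Now $g^{-1}\psi$ lies in $A$ and normalizes $H$, so it is fixed by $\zeta$. As $p\ne3$, it is trivial. Distinct elements of $G$ give distinct isomorphisms, since they act differently on $Y/H$.
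\qed

\begin{thm}\label{local}
Let a finite group $G$ act on an affine scheme $Z$ of finite type over $\Qb$. Then $[Z/G]$ has a Zariski open cover by stacks isomorphic to open substacks of $\M^{\rm sm}$.
\end{thm}
\Pf By lemma \ref{etale} we may shrink $Z^\circ$ so that $\Psi$ is \'etale. By lemma \ref{isom} it is fully faithful on $\C$-points, hence an open immersion. The construction is defined over $\Qb$, so the neighbourhoods $Z^\circ$ of the points $z\in Z(\Qb)$ cover $Z$.
\qed

\section{Applications to moduli}

Theorem \ref{mainthm} bounds the codimension in which bad singularities first appear, in any family with a linear parameter space.

\begin{cor}
Let $X\to U$ be a family of canonical surfaces over an open subset of $\P^N$, $N\ge11$, whose fibres are not all isomorphic. Then $\P^N\setminus U$ has a component of codimension at most $11$.
\end{cor}
\Pf Otherwise a general linear subspace of dimension $11$ lies in $U$. The family is trivial on it, so two general fibres are isomorphic.
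\qed

\begin{ex}{\rm
Plane curves of large even degree with a singularity which is not simple form a set of codimension $8$: a quadruple point imposes $10-2$ conditions, and a triple point with an infinitely near triple point imposes $11-2$. So for general forms $F_0,\dots,F_7$ of this degree, the double planes $w^2=\sum t_i^2F_i$ form a family of canonical surfaces over $\P^7$. It has both smooth and singular fibres. The largest $N$ for which there is a nonconstant morphism $\P^N\to\M$ is therefore between $7$ and $10$. We do not know its exact value.}
\end{ex}

Theorem \ref{mainthm} concerns the stack: a morphism to the coarse moduli space need not come from a family. By theorem \ref{local}, on the other hand, every $\P^N$ is covered by open subsets which are open substacks of $\M^{\rm sm}$. More generally:

\begin{cor}
A stack of finite type over $\Qb$ has a Zariski open cover by open substacks of $\M$ if and only if it has one by quotients of affine schemes by finite groups.
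\end{cor}
\Pf The connected components of $\M$ are quotient stacks with quasiprojective coarse space \cite{Gi}, so they are Zariski locally of the form $[Z/G]$ by \cite[\S5]{Kr}. The converse is theorem \ref{local}.
\qed

If $z$ is a fixed point of $G$, theorem \ref{local} gives a surface $X$ with $Aut(X)=G$ whose Kuranishi space is $G$-isomorphic to the germ $(Z,z)$. For surfaces, this extends the two applications of \cite{FP} recalled in the introduction as follows.

\begin{cor}
Let $G_1,\dots,G_k$ be subgroups of a finite group $G$, and let $d_1,\dots,d_k$ be positive integers. There is a smooth surface $X$ with ample canonical class and $Aut(X)=G$ which lies on exactly $k$ irreducible components of the moduli space, the $i$-th of dimension $d_i$ and with generic automorphism group $G_i$.
\end{cor}
\Pf In the representation $\bigoplus_i\bigoplus_{G/G_i}\Qb^{d_i}$ of $G$, let $Z$ be the union of the summands $\Qb^{d_i}$. Apply theorem \ref{local} at the origin.
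\qed

\section{Construction of the branch divisor}

In this section we prove proposition \ref{config}. Incidences can fix the coefficients of a curve, but doing so takes auxiliary curves in general position, whose coefficients must be fixed in turn. We therefore arrange the blocks in a cycle, each fixing the parameters of the next two. The basic tool is a form of von Staudt's calculus, which also underlies Mn\"ev's theorem \cite{Mn}.

Let $\A$ be a finite set of linear forms, taken up to scalars, in some indeterminates. Substitute sections of a line bundle on $Y$ for the indeterminates, in such a way that any three independent forms of $\A$ stay independent. A {\em realization} of $\A$ on a deformation of $Y$ and of the bundle over $R$ is a choice of lifts $\tilde a$ of the sections $a\in\A$, such that $\tilde c\in R\tilde a+R\tilde b$ whenever $a,b,c$ are distinct and dependent.

\begin{lem}\label{staudt}
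Let $k$ be a number field and $S\subset k^r\setminus0$ a finite set containing the standard basis. There is a finite set $\A$ of forms over $k$ in $y_1,\dots,y_r,u_0,u_1,u_2$, containing the $u_a$ and the $y_j-u_a$, such that:

{\rm (i)} the forms in $\A$ not involving $u$ are exactly the $\mu\cdot y$, $\mu\in S$;

{\rm (ii)} for every realization there is a linear lift $a\mapsto\hat a$ of all the forms such that $\tilde a\in R^*\hat a$ for $a\in\A$.
\end{lem}
\Pf Start with the indeterminates and the forms $u_1-u_0$, $u_2-u_0$, $y_j-u_0$. Rescale the lifts of the indeterminates so that (ii) holds for these forms; this defines $a\mapsto\hat a$. Call a form {\em fixed} if (ii) holds for it. A form lying on two distinct pencils, each spanned by fixed forms, is fixed. So we may add $u_1-u_2$ and the $y_j-u_a$.

In the plane spanned by the $u_a$ we now have a projective frame, and von Staudt's constructions of sums, products and quotients consist of applications of this rule. Let $k=\Q(\theta)$, and add $u_0+\theta u_1$. Its lift is proportional to $\hat u_0+\tilde\theta\hat u_1$ for some $\tilde\theta\in R$ lifting $\theta$. The construction of the minimal polynomial of $\theta$ forces $\tilde\theta$ to be a root of it, so $\tilde\theta=\theta$. Any finite set of forms $v\ne0$ over $k$ in the $u_a$ can then be fixed.

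Next we can fix any form $w+v$, with $w$ a form in $y$ and $v\ne0$, by induction on the number of terms of $w$. For $v$ not proportional to $u_a$, resp.\ to $v'$, use
\begin{align*}
y_j+v&\in\langle y_j,v\rangle\cap\langle y_j-u_a,\,v+u_a\rangle,\\
w+\lambda y_j+v&\in\langle w+v,y_j\rangle\cap\langle w+v',\,\lambda y_j+v-v'\rangle.
\end{align*}
Finally $\mu\cdot y\in\langle\mu\cdot y-u_0,u_0\rangle\cap\langle\mu\cdot y-u_1,u_1\rangle$. Apart from the $y_j$, all the auxiliary forms involve $u$.
\qed

\begin{constr}{\rm
Embed $T$ in a projective space, $H$-equivariantly, and compose with a Veronese embedding of high degree. Let $L=\O_T(1)$, let $W_1$ be the space of linear forms, and regard elements of $W_2=W_1\otimes W_1$ as sections of $L^2$. We may assume that the closure $\overline T$ is cut out by quadrics, and that $W_1$ and $W_2$ separate $1$-jets at any three points. Then the jets of a form at $\phi(y),\phi(hy),\phi(h^2y)$ give arbitrary jets on $Y$ at $y,hy,h^2y$.

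Choose general bases $(e_i)$ and $(f_i)$ of $W_1$ over $\Qb$. The {\em base members} are given by the forms $e_i$, $f_i$ and, for $i\ne0$, $e_0+e_i$, $f_0+f_i$. They satisfy (a), by Bertini's theorem. Let $m=(m_1,\dots,m_r)$ be the basis of $W_2$ formed by the $e_i\otimes f_j$, and let $\eps_{ij}$ be the corresponding coordinate vectors. Choose finitely many vectors $q$ such that the bilinear forms $q\cdot m$ cut out the scheme $\overline T$, embedded diagonally in the product of two projective spaces. Let $k_0$ be a number field over which all these data are defined.

Consider the following conditions on forms in $W_1$ or $W_2$, and on the curves they define on $Y$ or the translates of these curves:
\begin{itemize}
\item a curve is singular, two are not transversal, or three have a common point;
\item at most four forms are dependent on $Y$, or $r$ forms do not span $W_2$.
\end{itemize}
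Each is a closed condition over $k_0$. Let $d$ bound the degrees of equations for all of them.

For $t\in\Z/n$ choose a tuple
$$\gamma_t=(y_1,\dots,y_r,u_0,u_1,u_2,u'_0,u'_1,u'_2)$$
of elements of $W_2$. We take as the coordinates of all these tuples $(d+1)$-th roots of distinct large primes. Then the monomials of degree at most $d$ in the coordinates of $\gamma_t$ are independent over $k_t=k_0(\gamma_s\mid s\ne t)$. This has the following consequence.

\smallskip
$(**)$ {\em Suppose that some forms depend on $\gamma_t$ in an affine linear way, with coefficients in $k_t$. If they avoid one of the conditions above for a general complex value of $\gamma_t$, then they avoid it for the chosen value.}

\smallskip
Put $y'_j=m_j-y_j$, and let $\Xi_t$ consist of the forms $y_j$, $y'_j$, $u_a$, $u'_a$, $y_1-u_a$, $y'_1-u'_a$. Let $S_t$ consist of the following vectors $\mu$:
\begin{enumerate}
\item the $\eps_{ij}$, the $\eps_{ij}+\eps_{0j}$ for $i\ne0$, and the $\eps_{ij}+\eps_{i0}$ for $j\ne0$;
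\item $\eps_{00}+q$ and $\eps_{11}+q$, for each equation $q$;
\item those for which $\mu\cdot m\in\Xi_{t+1}\cup\Xi_{t+2}$.
\end{enumerate}
Apply lemma \ref{staudt} to $S_t$, over the field $k_0(\gamma_{t+1},\gamma_{t+2})$, to get $\A_t$. The $t$-th block has two {\em halves}, given by the forms $\A_t(y,u)$ and $\A_t(y',u')$. The set $\mathcal C$ consists of the base members and the $n$ blocks.

For $\mu\in S_t$ we call $\mu\cdot y$ and $\mu\cdot y'$ {\em twins}. Their sum is $\mu\cdot m$, whose divisor on $T$ is the sum of one or two elements of $\mathcal C$ outside the $t$-th block.}
\end{constr}

\begin{lem}\label{general}
Properties {\rm(a), (b), (c)} hold. Three independent forms in one half of a block are independent on $Y$.
\end{lem}
\Pf Consider at most three members or translates, not all coming from base members. Since $n\ge7$, they involve a block $t$ such that the blocks $t-1$ and $t-2$ are not involved. So $(**)$ applies to $\gamma_t$, which we may treat as general. Call a curve {\em moving} if it comes from this block. Its equation has a nonzero linear part in $\gamma_t$. Call moving curves {\em independent} if those translated by the same element of $H$ have independent linear parts. The jets of independent curves at a point of $Y$ are then arbitrary, and the usual dimension counts apply.

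In particular each curve is smooth. Two moving curves are dependent only if they are twins. In that case their intersection is that of $\mu\cdot y$ with the fixed reduced curve $\mu\cdot m$. Hence any two curves are transversal.

For three curves, let $l$ be the maximal number of independent moving ones. The common points are cut out by $l$ general equations and $3-l$ fixed ones. If $l=3$ there are none.

If $l=2$ there are none unless the fixed equation vanishes on $Y$. It is the equation of a curve which does not move, or it comes from a relation among moving curves. In a relation involving both halves, one half contributes a single form. This form cannot contain $u$ or $u'$, so by lemma \ref{staudt}(i) the fixed equation is some $\mu\cdot m$ with $\mu\in S_t$, and it is nonzero on $Y$. There remains the case of three forms of one half lying in a pencil.

If $l=1$ there are none unless the two fixed equations have a common component. So we have two twins and a component of $\mu\cdot m$. The other component of $\mu\cdot m$, if any, avoids the common points.

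In the two remaining cases the assertion of (a) is clear. They also show that a multiple point involves at most two blocks, and that the member $u_0$ of block $s$ shares multiple points only with members of the blocks $s$, $s-1$, $s-2$. This gives (b). For (c) take $y_1,\dots,y_r$, which span $W_2$. Finally, three independent forms of one half have no common zero on $Y$, whereas three dependent sections of an ample bundle have one.
\qed

\begin{lem}
Properties {\rm(d)} and {\rm(e)} hold.
\end{lem}
\Pf The curves $e_i$ and $e_0+e_i$ determine the pullbacks of the $e_i$ up to a common factor. This proves (e) and the uniqueness in (d).

Let $Y_R$ be as in (d). As $H^1(\O_Y)=0$, the deformed members are given by sections $\tilde s$ of $\Theta_R$ or $\Theta_R^2$, for a single deformation $\Theta_R$ of $\Theta$. Let $s',s''$ define members of the same degree, and let $s$ be another element of their pencil whose divisor is a sum of members. Each base point is a multiple point, so $\tilde s$ vanishes on the scheme $\{\tilde s'=\tilde s''=0\}$. By the Koszul complex and Kodaira vanishing,
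\begin{equation}\label{pencil}
\tilde s\in R\tilde s'+R\tilde s''.
\end{equation}

We can thus scale the $\tilde e_i$ and $\tilde f_i$ so that $\tilde e_0+\tilde e_i$ and $\tilde f_0+\tilde f_i$ define the corresponding members. Let $\tilde m$ be the tuple of the products $\tilde e_i\tilde f_j$. By (\ref{pencil}) and lemmas \ref{staudt} and \ref{general}, the two halves of each block are given by linear lifts $(\hat y,\hat u)$ and $(\hat y',\hat u')$. All the linear independences used below follow from $(**)$.

\smallskip\noindent{\sc First step:} {\em we may assume that $\hat y+\hat y'=\tilde m$.} By (\ref{pencil}), $\tilde m_j=\alpha_j\hat y_j+\beta_j\hat y'_j$ with $\alpha_j,\beta_j\in R$ lifting $1$. If $m_j+m_l$ is one of the products $(e_0+e_i)f_{i'}$ or $e_i(f_0+f_{i'})$, then $\tilde m_j+\tilde m_l$ is a combination of $\hat y_j+\hat y_l$ and $\hat y'_j+\hat y'_l$. Since $y_j,y_l,y'_j,y'_l$ are independent on $Y$, we get $\alpha_j=\alpha_l$ and $\beta_j=\beta_l$. These pairs connect all the indices, so it is enough to rescale each half.

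\smallskip\noindent{\sc Second step:} {\em the equations of $T$ hold.} Let $\mu=\eps_{00}+q$ and $\mu'=\eps_{11}+q$. By (\ref{pencil}), $\tilde e_0\tilde f_0$ lies in the span of $\mu\cdot\hat y$ and $\mu\cdot\hat y'$, and so does $\mu\cdot\tilde m=\tilde e_0\tilde f_0+q\cdot\tilde m$. Arguing in the same way with $\mu'$, we find
$$q\cdot\tilde m\in\langle\mu\cdot\hat y,\ \tilde e_0\tilde f_0\rangle\cap\langle\mu'\cdot\hat y,\ \tilde e_1\tilde f_1\rangle=0.$$
So $(\tilde e,\tilde f)$ defines a morphism $\phi_R:Y_R\to\overline T$ extending $\phi$. It maps into the open subscheme $T$.

\smallskip\noindent{\sc Final step:} {\em all the members are pullbacks by $\phi_R$.} Let $\xi=\mu\cdot m\in\Xi_t$. By (\ref{pencil}), $\hat\xi$ lies in the span of $\mu\cdot\tilde m$ and $\mu\cdot\hat y$, where $\hat y$ may be taken from either of the blocks $t-1$, $t-2$. These two spans meet in $R\,\mu\cdot\tilde m$. Hence $\hat\xi=c_\xi\phi_R^*\xi$ with $c_\xi\in R$. The relation $\hat y_j+\hat y'_j=\tilde m_j$ in the block $t$ gives $c_\xi=1$ for $\xi=y_j,y'_j$. The forms $y_1-u_a$ and $y'_1-u'_a$ then give $c_\xi=1$ for $\xi=u_a,u'_a$. So both linear lifts agree with $\phi_R^*$.
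\qed

This completes the proof of proposition \ref{config}, and with it that of theorem \ref{local}.

\end{document}
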